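\documentclass{amsart}
\usepackage{amssymb}

\def\cdh{\mathrm{cdh}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\def\uO{\underline{\Omega}}
\def\pH{{}^p\cH}
\def\oo{\otimes}
\def\eps{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divisor}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
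\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{subremark}{Remark}[equation]

\begin{document}

\title{Vorst's conjecture with depth in place of dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local ring essentially of finite type over a field of
characteristic zero. We show that $R$ is regular as soon as it is
$K_{1+\depth R}$-regular. This comes from a Lefschetz theorem: the complex links
of a $K_n$-regular variety are rationally acyclic through degree $n-2$, no matter
how large the dimension is.

We also show that $K_n$-regular rings satisfy Serre's condition $(S_n)$, and
that $K_3$-regular complex varieties are $\Q$-factorial.
\end{abstract}
\maketitle

A ring is $K_n$-regular if adjoining finitely many polynomial variables never
changes its $K_n$. Regular rings have this property for all $n$. In 1979,
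Vorst \cite{Vorst} proposed a converse for algebras essentially of finite type
over a field:

\begin{center}
Does $K_{1+\dim R}$-regularity imply that $R$ is regular?
\end{center}

\noindent
In characteristic zero this was proved by Corti\~nas, Haesemeyer and Weibel
\cite{CHW}; see \cite{GH,KST} for positive characteristic. With Walker, they then
computed Bass' groups $NK_n(R)$ from Hochschild homology and $cdh$-cohomology
\cite{CHWW}, which makes $K_n$-regularity a condition on differential forms.

Recent work suggests that the dimension may be irrelevant. In characteristic zero,
a $K_2$-regular affine variety is normal \cite{HW}, and it is smooth if it is a
local complete intersection \cite{Shen} or toric \cite{HHW}. Finite quotient
singularities are studied in \cite{SS}, and negative degrees in \cite{BPS}.
One is led to ask:

\begin{center}
Does $K_2$-regularity already imply that $R$ is regular?
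\end{center}

\noindent
We do not settle this question. We prove instead that, with no restriction on
its singularities, a $K_n$-regular ring resembles a regular ring in a range of
degrees depending only on $n$. Here is the algebraic form of the result.

\begin{thm}\label{main1}
Let $R$ be essentially of finite type over a field of characteristic zero.
\begin{enumerate}
\item[a)] If $R$ is $K_n$-regular, then $R$ satisfies Serre's condition $(S_n)$.
\item[b)] If $R$ is local and $K_{1+\depth R}$-regular, then $R$ is regular.
\end{enumerate}
\end{thm}

The case $n=2$ of (a) is due to Haesemeyer and Weibel \cite{HW}. Part (b) follows
from (a) and the theorem of \cite{CHW}, which it strengthens. Over $\C$ it can be
combined with \cite[Theorem 0.2(b)]{CHWW}: a singular local ring has
$NK_m(R)\ne0$ for every $m>\depth R$.

Theorem \ref{main1} has a topological source. Recall that the \emph{complex link}
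of a variety $X\subset\C^N$ at a point $x$ is the Milnor fiber at $x$ of a general
linear function. It is contractible at a smooth point. For a local complete
intersection of dimension $d$ it has reduced cohomology only in degree $d-1$.

\begin{thm}\label{main2}
Let $X$ be a $K_n$-regular affine variety over $\C$, and let $L$ be its complex
link at a non-isolated point $x$.
\begin{enumerate}
\item[a)] $\tilde H^k(L,\Q)=0$ for all $k\le n-2$.
\item[b)] The monodromy of $H^k(L,\Q)$ is unipotent for all $k\le n$.
\item[c)] Let $\pi:\tilde X\to X$ be proper and an isomorphism over $X-\{x\}$,
and set $E=\pi^{-1}(x)$. For all $k\le n$, the natural map
$H^k(E,\C)\to H^k(L,\C)$ vanishes on the Hodge subspace $\Fil^1H^k(E,\C)$.
\end{enumerate}
\end{thm}

Part (c) has force already for $n=2$, and gives the following analogues of the
theorems of Auslander--Buchsbaum and Barth.

\begin{thm}\label{main3}
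a) Let $X$ be an affine variety over $\C$ which is either $K_3$-regular, or
$K_2$-regular with rational singularities. Then every Weil divisor on $X$ is
$\Q$-Cartier.

b) Let $V\subset\bbP^r_\C$ be smooth, connected and projective, with
$K_n$-regular affine cone. Then $H^k(\bbP^r,\Q)\cong H^k(V,\Q)$ for all
$k\le\min(n,\dim V)$.
\end{thm}

In particular, the question above has a positive answer for every variety with
rational singularities that admits a small resolution (Corollary \ref{small}).
Our method gives nothing for a singularity whose complex link has no cohomology in
low degrees, so it does not recover the theorem of \cite{Shen}.

The proof of Theorem \ref{main2} estimates one integral in two ways. The
$k$-cycles in the fiber $z=t$ of a general linear function can be chosen with
diameter $O(t)$ and volume $O(t^k)$, so K\"ahler forms have small periods on them.
On the other hand, when $cdh$-cohomology vanishes, each eigenvector of the
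monodromy is represented by a $cdh$ form with a pole of bounded order, and that
form has a large period. For a $K_n$-regular variety the two kinds of forms
coincide in low degrees. Bounding pole orders in this way goes back to Griffiths
\cite{Griffiths} and Deligne \cite{Del70}, and studying a singularity by the growth
of its periods goes back to Malgrange \cite{Malgrange} and Varchenko
\cite{Varchenko}.

The paper is arranged as follows. Section \ref{sec:forms} extracts what we need
from \cite{CHWW}. Section \ref{sec:cycles} gives the upper bound for periods, and
Section \ref{sec:poles} constructs the forms with poles. Theorems \ref{main2},
\ref{main1} and \ref{main3} are proved in Sections \ref{sec:links},
\ref{sec:depth} and \ref{sec:factorial}, respectively.

\subsection*{Notation}
Rings are commutative, $F$ is a field of characteristic zero, and a variety is a
reduced separated scheme of finite type over $\C$. Complexes are indexed
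cohomologically. On a variety $X$, differential forms are relative to $\C$, and
$\uO^i_X$ is the $i$th Du Bois complex \cite{DuBois}. Thus
$\uO^i_X=Rp_*\Omega^i_{Y_\bullet}$ for any smooth proper hypercovering
$p:Y_\bullet\to X$. For affine $X$, the coherent sheaf $\cH^j\uO^i_X$ corresponds
to the module $H^j_\cdh(X,\Omega^i)$; see \cite[Lemma 2.1]{Shen}. From Section
\ref{sec:cycles} on we use the analytic topology, and keep the same names for
coherent sheaves and their analytifications.

\section{$K$-regularity and $cdh$ differentials}\label{sec:forms}

Let $R$ be essentially of finite type over $F$. For a subfield $k\subseteq F$, let
$\cF_{HH}(R/k)=\bigoplus_i\cF^{(i)}_{HH}(R/k)$ be the fiber of the map from
Hochschild homology over $k$ to its $cdh$-fibrant replacement, as in
\cite[\S3]{CHWW}. Its $i$th summand is the fiber of
\[
L\Omega^i_{R/k}[i]\longrightarrow\mathbb H_\cdh(R,\Omega^i_{/k})[i].
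\]
Since the $cdh$-cohomological dimension is at most $\dim R$, the complex
$\cF_{HH}(R/k)$ has no cohomology above degree $\dim R+1$. The results of this
section are known in essence; compare \cite[\S4]{CHW} and \cite[\S2]{Shen}.

\begin{prop}\label{criterion}
The ring $R$ is $K_n$-regular if and only if $H^m\cF_{HH}(R/F)=0$ for all $m>-n$.
\end{prop}

\begin{proof}
With $\Q$ in place of $F$, this is \cite[4.1 and 4.4]{CHWW}. The transitivity
triangle of cotangent complexes for $\Q\to F\to R$ is natural in $R$. It therefore
gives $\cF^{(i)}_{HH}(R/\Q)$ a finite filtration with graded pieces
\[
\Omega^j_{F/\Q}\oo_F\cF^{(i-j)}_{HH}(R/F)[j],\qquad 0\le j\le i,
\]
the piece $j=0$ being a quotient. Suppose that $\cF_{HH}(R/F)$ has no cohomology
above degree $m$. Then the pieces with $j>0$ have none above degree $m-1$. Hence
$\cF_{HH}(R/\Q)$ has no cohomology above degree $m$, and the two complexes have
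the same $H^m$. So their top nonzero cohomology occurs in the same degree.
\end{proof}

\begin{cor}\label{forms}
If the affine variety $X$ is $K_n$-regular, then:
\begin{enumerate}
\item[a)] $\cH^j\uO^i_X=0$ for $j>0$ and $i\le n$;
\item[b)] $\Omega^i_X\to\cH^0\uO^i_X$ is onto for $i\le n$, and is injective for
$i\le n-1$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite[3.4]{CHWW}, the group $H^j_\cdh(X,\Omega^i)$ is
$H^{j+1-i}\cF^{(i)}_{HH}$ for $j>0$. The cokernel and kernel in (b) are
$H^{1-i}\cF^{(i)}_{HH}$ and $H^{-i}\cF^{(i)}_{HH}$. Now use Proposition
\ref{criterion}.
\end{proof}

\begin{lem}\label{permanence}
a) For any field extension $F\subseteq F'$, the ring $R$ is $K_n$-regular if and
only if $R\oo_FF'$ is.

b) Localizations of a $K_n$-regular $R$ are $K_n$-regular, and such an $R$ is a
localization of a $K_n$-regular algebra of finite type.

c) If $X$ is a $K_n$-regular affine variety and $f:X\to\A^s$ is a morphism, then
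the fiber of $f$ over a very general point is $K_n$-regular.
\end{lem}

\begin{proof}
Computing $cdh$-cohomology with a hyperresolution, we see that
$H^m\cF_{HH}(R/F)$ is a finitely generated $R$-module whose formation commutes
with localization and with extension of the field $F$. Only finitely many of these
modules with $m>-n$ can be nonzero. So (a) and (b) follow from Proposition
\ref{criterion}.

For (c), descend $f$ to $f_0:X_0\to\A^s_{F_0}$, where $F_0\subset\C$ is finitely
generated. By (a) and (b), the generic fiber of $f_0$ is $K_n$-regular. If the
coordinates of $b\in\C^s$ are algebraically independent over $F_0$, then
$f^{-1}(b)$ is the base change of this generic fiber along $F_0(b)\subset\C$.
Apply (a) once more.
\end{proof}

\section{Small cycles}\label{sec:cycles}

In this section $X\subset\C^N$ is any closed subvariety having the origin as a
non-isolated point, and $\fm$ is the maximal ideal there. We write $B_r$ for the
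closed ball of radius $r$. Fix an algebraic Whitney stratification of $X$ in which
$\{0\}$ is a stratum. A linear form $z$ is \emph{general} if it does not vanish
identically on any limit $\lim T_{y_\nu}S$, where $S\ne\{0\}$ is a stratum and
$y_\nu\to0$. Such forms exist \cite{GM}, and we fix one. These limits lie in the
Zariski tangent space, so $z\notin\fm^2$.

\begin{lem}\label{transverse}
There are constants $\eps_0,C>0$ with the following property. If $y$ lies in a
stratum $S$ and $0<|y|\le\eps_0$, then $z:S\to\C$ is a submersion at $y$. If
moreover $|y|\ge C|z(y)|$, then $(z,|\cdot|):S\to\C\times\R$ is a submersion
at~$y$.
\end{lem}

\begin{proof}
The first claim is immediate from the choice of $z$. Suppose the second fails.
Then some stratum $S$ contains points $y_\nu\to0$ such that
$z(y_\nu)/|y_\nu|\to0$ and $y_\nu$ is orthogonal to $T_{y_\nu}S\cap\ker z$. We may
assume that $T_{y_\nu}S\to T$ and $y_\nu/|y_\nu|\to v$. Then $z(v)=0$, and
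$v\in T$ by Whitney's condition (b). As $z$ is nonzero on $T$, the spaces
$T_{y_\nu}S\cap\ker z$ converge to $T\cap\ker z$. So the unit vector $v$ is
orthogonal to itself, which is absurd.
\end{proof}

Take $0<\eps\le\eps_0$ and $0<\delta<\eps/C$, and let $\Delta$ be the closed disk
of radius $\delta$. Set
\[
L_t=X\cap B_\eps\cap z^{-1}(t),\qquad
T^*=X\cap B_\eps\cap z^{-1}(\Delta-\{0\}).
\]
By Lemma \ref{transverse} and Thom's first isotopy lemma, $z:T^*\to\Delta-\{0\}$
is a fibration, whose fiber is the complex link $L$. Shrinking $\eps$ and $\delta$
does not change these spaces up to homotopy. For the same reason, the function
$|\cdot|$ fibers the part of $L_t$ with $C|t|\le|y|\le\eps$ trivially over an
interval. Therefore
\begin{equation}\label{retract}
L_t'=L_t\cap B_{C|t|}\quad\text{is a deformation retract of }L_t.
\end{equation}
We identify the homology groups of the fibers $L_t$, $0<t\le\delta$, by transport
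along the real axis. K\"ahler forms can be integrated over semialgebraic, or
subanalytic, chains in $X$, and Stokes' formula holds; see \cite{BH}.

\begin{lem}\label{volume}
Let $\gamma\in\tilde H_k(L,\Z)$. For small $t>0$ there are semialgebraic cycles
$\gamma_t$ in $L'_t$ representing $\gamma$ such that, for all $j\ge0$,
\[
\int_{\gamma_t}\omega=O(t^{k+j})\qquad\text{whenever }
\omega\in\fm^j\Omega^k_{X,0}.
\]
\end{lem}

\begin{proof}
By Hardt's theorem \cite[9.3.2]{BCR}, the semialgebraic family $\{L_t'\}$ is
semialgebraically trivial over some interval $(0,\delta')$. Triangulate one fiber,
represent $\gamma$ by a simplicial cycle using \eqref{retract}, and move this cycle
by the trivialization. This defines $\gamma_t$.

For each simplex $s_t$ of $\gamma_t$, the rescaled sets $t^{-1}s_t$ form a
semialgebraic family of $k$-dimensional subsets of $B_C$. The number of isolated
points in which they meet an affine subspace is uniformly bounded. By the
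Cauchy--Crofton formula, so are their $k$-volumes \cite[Chapter 5]{YC}. Hence $s_t$
has volume $O(t^k)$. Finally, $\omega$ is the restriction of a holomorphic form on
$\C^N$ whose coefficients are $O(t^j)$ on $B_{Ct}$.
\end{proof}

\begin{prop}\label{upper}
Let $\gamma_t$ be as in Lemma \ref{volume}, and let $\sigma\in\Omega^k_{X,0}$.
\begin{enumerate}
\item[a)] We have $\int_{\gamma_t}\sigma=O(t^{k+1})$.
\item[b)] If $dz\wedge d\sigma=0$ in $\Omega^{k+2}_{X,0}$, then
$\int_{\gamma_t}\sigma=O(t^{k+2})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose linear forms $x_1=z,x_2,\dots,x_e$ giving a basis of $\fm/\fm^2$. Write
$\sigma=\sigma_0+\sigma_1+\sigma'$, where $\sigma'\in\fm^2\Omega^k_{X,0}$ and
$\sigma_j$ is a form in $x_1,\dots,x_e$ with homogeneous coefficients of degree
$j$. The constant form $\sigma_0$ is closed on $\C^N$, so it has integral zero over
the reduced cycle $\gamma_t$. Lemma \ref{volume} now gives (a).

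We have $\Omega^{k+2}_{X,0}/\fm\Omega^{k+2}_{X,0}=\wedge^{k+2}(\fm/\fm^2)$, and
the image of $dz\wedge d\sigma$ in this space is the constant form
$dz\wedge d\sigma_1$. In case (b) that form is therefore zero on $\C^N$. This means
that $\sigma_1$ is closed on the affine space $z=t$, so its integral over
$\gamma_t$ vanishes too. Only $\sigma'$ remains.
\end{proof}

\section{Forms with poles}\label{sec:poles}

Let $z$ be a regular function on a variety $X$, let $x$ be a point of
$Z=z^{-1}(0)$, and let $j:X-Z\to X$ be the inclusion. For $0\le\alpha\le1$, let
$\cV_\alpha$ be the local system on $X-Z$ spanned by the branches of $z^\alpha$.
On a manifold, it is resolved by the de Rham complex with differential
$\nabla=d-\alpha\,dz/z$.

Suppose that a germ $\sigma\in(\cH^0\uO^k_X)_x$ satisfies
\begin{equation}\label{closed}
z\,d\sigma=(k+\alpha)\,dz\wedge\sigma\qquad\text{in }(\cH^0\uO^{k+1}_X)_x.
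\end{equation}
Then $z^{-k}\sigma$ is a $\nabla$-closed form on any smooth proper hypercovering of
$X-Z$, near $x$. It defines a class
$[z^{-k}\sigma]\in(R^kj_*\cV_\alpha)_x$.

\begin{prop}\label{poles}
Assume that $\cH^q\uO^i_X=0$ near $x$ whenever $q>0$ and $i\le k$.
\begin{enumerate}
\item[a)] If $0<\alpha\le1$, every element of $(R^kj_*\cV_\alpha)_x$ equals
$[z^{-k}\sigma]$ for some $\sigma$ satisfying \eqref{closed}.
\item[b)] Let $\alpha=0$, let $\pi:\tilde X\to X$ be proper and an isomorphism over
$X-\{x\}$, and set $E=\pi^{-1}(x)$. Then the same holds for every element in the
image of
\[
\Fil^1H^k(E,\C)\subseteq(R^k\pi_*\C)_x\longrightarrow(R^kj_*\C)_x.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth proper hypercovering $p:Y_\bullet\to X$ such that, on each
connected component $Y$ of each term, either $z$ vanishes identically or
$\divisor(z)$ has simple normal crossing support $D$. Call $Y$ \emph{vertical} in
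the first case and \emph{horizontal} in the second. In case (b) we also ask that
each horizontal component lift to $\tilde X$. This can all be arranged, since
hypercoverings are built one degree at a time and the new components may be blown
up freely \cite[6.2.5]{Del74}. The structure maps of $Y_\bullet$ send horizontal
components to horizontal components. The lifts to $\tilde X$ are compatible with
these maps, because they are unique.

We consider two complexes of sheaves on $Y_\bullet$. The complex $\cC$ is the
direct image of $(\Omega^\bullet,\nabla)$ from the open subset $z\ne0$. The
inclusion of that subset is a Stein map, so cohomological descent gives
$Rp_*\cC\simeq Rj_*\cV_\alpha$. The complex $\cB$ has terms
$\cB^i=\Omega^i_{Y_\bullet}$, and differential
\[
\omega\longmapsto z\,d\omega-(i+\alpha)\,dz\wedge\omega.
\]
Dividing by $z^i$ in degree $i$ is a map of complexes $\cB\to\cC$.

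The stupid filtration of $\cB$ gives a spectral sequence
\[
E_1^{i,q}=(\cH^q\uO^i_X)_x\Longrightarrow(R^{i+q}p_*\cB)_x.
\]
By assumption, the edge map $E_2^{k,0}\to(R^kp_*\cB)_x$ is onto. The elements of
$E_2^{k,0}$ are represented by the solutions of \eqref{closed}. So it suffices to
show that the classes in question lift to $(R^kp_*\cB)_x$.

For (a), define a third complex $\cA$ to be zero on vertical components, and
\[
\cA=\bigl(\Omega^\bullet_Y(\log D)(-\lceil\alpha\divisor(z)\rceil),\nabla\bigr)
\]
on horizontal ones. Its sections are sums of logarithmic forms multiplied by
holomorphic functions which are $O(|z|^\alpha)$. This description shows that they
are preserved by pullback between horizontal components. Because $\alpha>0$, they
lie in $\Omega^i_Y(\log D)(-D)$. So they are holomorphic, and pull back to zero on
any manifold mapping into $D$. Thus multiplication by $z^i$ in degree $i$ is a map
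$\cA\to\cB$ of complexes on all of $Y_\bullet$, and the composite
$\cA\to\cB\to\cC$ is the inclusion.

Along a component of $\divisor(z)$ of multiplicity $m$, the residue of $\nabla$ on
$\cA^0$ is $\lceil\alpha m\rceil-\alpha m\in[0,1)$. Hence $\cA\to\cC$ is a
quasi-isomorphism, by Deligne's comparison theorem \cite[II.3.13]{Del70}. This
proves (a).

For (b) we may assume $k>0$, since $\Fil^1H^0=0$. The Mayer--Vietoris triangle for
$\pi$ gives an exact sequence
\[
(\cH^k\uO^0_X)_x\longrightarrow(R^k\pi_*\uO^0_{\tilde X})_x\longrightarrow
H^k(E,\uO^0_E)=H^k(E,\C)/\Fil^1,
\]
whose first term is zero. So a class $\eta\in\Fil^1H^k(E,\C)$ dies in
$(R^k\pi_*\uO^0_{\tilde X})_x$. It therefore lifts to the cohomology of the first
step of the Hodge filtration on the Du Bois complex of $\tilde X$.

Now let $\cA$ be zero on vertical components and $\Omega_Y^{\ge1}$ on horizontal
ones. Pulling back from $\tilde X$, we obtain a class in $(R^kp_*\cA)_x$ with the
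same image as $\eta$ in $(R^kj_*\C)_x$. For $i\ge1$, the form $z^i\omega$ pulls back
to zero on vertical components. So $\cA\to\cC$ again factors through $\cB$.
\end{proof}

\begin{lem}\label{periods}
Suppose that $\sigma$ satisfies \eqref{closed} and is the image of a K\"ahler form,
also written $\sigma$. Let $U$ be an open subset of $X-Z$, close to $x$, and
trivialize $\cV_\alpha$ on $U$ by a branch of $z^\alpha$. Then the value of
$[z^{-k}\sigma]$ on a semialgebraic cycle $\gamma$ in $U$ is
$\int_\gamma z^{-k-\alpha}\sigma$.
\end{lem}

\begin{proof}
Integration of $\theta=z^{-k-\alpha}\sigma$ is a cochain on subanalytic chains in
$U$. The form $d\theta$ pulls back to zero on $Y_0$. Outside a subset of smaller
dimension, every subanalytic simplex lifts analytically along the proper surjection
$Y_0\to X$, so $d\theta$ integrates to zero over it. Thus our cochain is a cocycle.
Its pullback to $Y_\bullet$ is integration of the de Rham cocycle that defines
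$[z^{-k}\sigma]$. Since $p^*$ is an isomorphism on cohomology, the two classes
agree.
\end{proof}

\section{The complex link of a $K_n$-regular variety}\label{sec:links}

We can now compare the two estimates.

\begin{proof}[Proof of Theorem \ref{main2}]
Embed $X$ in $\C^N$ with $x=0$, choose a general linear form $z$, and use the
notation of Section \ref{sec:cycles}. Fix $0\le k\le n$. By Corollary \ref{forms},
Proposition \ref{poles} applies, and every germ in $\cH^0\uO^k_X$ comes from a
K\"ahler form.

Let $\eta\in H^k(L,\C)$ be an eigenvector of the monodromy. Its eigenvalue is a
root of unity, by the monodromy theorem \cite{Le}. So for some $\alpha\in(0,1]$,
the class $\eta$ is a global section of $R^kz_*\cV_\alpha$ on $\Delta-\{0\}$. Here
$\alpha=1$ exactly when the eigenvalue is $1$. The base has the homotopy type of a
circle, so $\eta$ lifts to
\[
H^k(T^*,\cV_\alpha)=(R^kj_*\cV_\alpha)_0.
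\]
By Proposition \ref{poles}(a), this lift equals $[z^{-k}\sigma]$ for a K\"ahler
form $\sigma$ satisfying \eqref{closed}. Given $\gamma\in\tilde H_k(L,\Z)$, choose
cycles $\gamma_t$ as in Lemma \ref{volume}. They shrink to the origin, so Lemma
\ref{periods} gives
\begin{equation}\label{key}
\int_{\gamma_t}\sigma=t^{k+\alpha}\langle\eta,\gamma\rangle
\qquad\text{for all small }t>0.
\end{equation}

If $\alpha<1$, then \eqref{key} and Proposition \ref{upper}(a) force
$\langle\eta,\gamma\rangle=0$ for every $\gamma$. So $\eta$ vanishes in reduced
cohomology. As the monodromy fixes the constants in $H^0$, this is impossible, and
(b) follows.

Now suppose that $k\le n-2$. By Corollary \ref{forms}(b), the equation
\eqref{closed} already holds in $\Omega^{k+1}_{X,0}$. Applying $d$ to it gives
\[
(k+1+\alpha)\,dz\wedge d\sigma=0\qquad\text{in }\Omega^{k+2}_{X,0}.
\]
By Proposition \ref{upper}(b), the left side of \eqref{key} is $O(t^{k+2})$. So
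every eigenvector vanishes in reduced cohomology. For $k>0$ this forces
$H^k(L,\C)=0$. For $k=0$ the monodromy is a permutation, so $H^0(L,\C)$ is spanned
by eigenvectors and $L$ is connected. This proves (a).

For (c), let $k>0$ and let $\eta\in H^k(L,\C)$ come from $\Fil^1H^k(E,\C)$.
Proposition \ref{poles}(b) and Lemma \ref{periods} give \eqref{key} with
$\alpha=0$. By Proposition \ref{upper}(a), we get $\eta=0$.
\end{proof}

\begin{subremark}
The proof uses $K$-theory only through Corollary \ref{forms}. So Theorem
\ref{main2} holds, for instance, whenever $\Omega^i_X\to\uO^i_X$ is a
quasi-isomorphism for all $i\le n$.
\end{subremark}

\section{Depth}\label{sec:depth}

Applied to normal slices, Theorem \ref{main2} bounds the perverse cohomology of
the constant sheaf. The relation between complex links and topological depth used
here is that of Hamm and L\^e \cite{HL}.

\begin{thm}\label{perverse}
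Let $X$ be an irreducible $K_n$-regular affine variety of dimension $d$, with
$n\ge2$. Then for every $j<d$,
\[
\dim\supp\pH^j(\Q_X)\le j-n.
\]
In particular, $\pH^j(\Q_X)=0$ for $j<\min(n,d)$.
\end{thm}

\begin{proof}
Fix a Whitney stratification of $X\subset\C^N$, and let $S$ be a stratum of
dimension $s<d$. Choose a linear map $f:\C^N\to\C^s$ which is generically \'etale
on $S$. A very general fiber of $f$ meets $S$ transversally in a nonempty set. Its
intersection with $X$ is then a normal slice to $S$, of positive dimension, and it
is $K_n$-regular by Lemma \ref{permanence}(c). By definition, the complex link of
this slice is the complex link $L_S$ of the stratum. So Theorem \ref{main2}(a)
gives
\begin{equation}\label{slices}
\tilde H^k(L_S,\Q)=0\qquad\text{for all }k\le n-2.
\end{equation}

Taking the normal Morse group along $S$, shifted by $s$, is exact for the perverse
$t$-structure; see \cite[II.6.A]{GM} and \cite[\S10.3]{KS}. Hence the Morse group
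of $\pH^j(\Q_X)$ along $S$ is $\tilde H^{j-s-1}(L_S,\Q)$. Suppose that $j<d$ and
that $S$ is open in the support of $\pH^j(\Q_X)$. Then $s<d$, because $\Q_X[d]$ is
perverse on the smooth locus, and the Morse group along $S$ is nonzero. By
\eqref{slices}, $j-s-1\ge n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A $K_1$-regular ring is reduced. This settles (a) for $n\le1$, so let $n\ge2$.
Serre's condition is preserved by localization and is insensitive to extension of
the ground field. By Lemma \ref{permanence}, we may therefore assume that $R$ is of
finite type over $\C$. As $R$ is normal \cite{HW}, we may also assume that
$X=\Spec R$ is irreducible, of dimension $d$.

Write $R=P/I$, where $P=\C[x_1,\dots,x_N]$. The case $i=0$ of Corollary
\ref{forms} says that $X$ has Du Bois singularities. For such $X$, Ma, Schwede and
Shimomoto \cite{MSS} proved that the natural maps
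\[
\Ext^q_P(R,P)\longrightarrow H^q_I(P)
\]
are injective for all $q$. Under the Riemann--Hilbert correspondence,
$H^{N-j}_I(P)$ corresponds to the Verdier dual of $\pH^j(\C_X)$, so these two
objects have the same support. By Theorem \ref{perverse},
\begin{equation}\label{ext}
\dim\Ext^{N-j}_P(R,P)\le j-n\qquad\text{for all }j<d.
\end{equation}

Let $\fp$ be a prime of $R$, put $s=\dim R/\fp$ and $q=\depth R_\fp$, and suppose
that $R_\fp$ is not Cohen--Macaulay. Then $s+q<d$. By the Auslander--Buchsbaum
formula, $\Ext^{N-s-q}_P(R,P)_\fp\ne0$. Taking $j=s+q$ in \eqref{ext} gives
$s\le s+q-n$, that is, $q\ge n$. This proves (a).

If $R$ is local of depth $q$ and $K_{q+1}$-regular, then (a) gives
$q\ge\min(q+1,\dim R)$. Hence $q=\dim R$, and $R$ is regular by
\cite[Theorem 0.1]{CHW}.
\end{proof}

\begin{ex}
Let $X$ consist of two copies of $\A^d$, $d\ge1$, meeting transversally at a point.
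Milnor's Mayer--Vietoris sequence for a pair of surjections
\cite[Theorem 6.4]{Milnor} shows that $X$ is $K_1$-regular. At the singular point
the depth is $1$ and the complex link is disconnected. So the index $1+\depth R$ in
Theorem \ref{main1}(b) cannot be replaced by $\depth R$, and the bound $n-2$ in
Theorem \ref{main2}(a) cannot be replaced by $n-1$.
\end{ex}

\section{Divisors and cones}\label{sec:factorial}

To prove Theorem \ref{main3}(a), we need to pass from the complex link back to a
punctured neighborhood.

\begin{lem}\label{inject}
Let $X$ be an irreducible $K_2$-regular affine variety of dimension at least $3$.
Let $U$ be the intersection of $X$ with a small punctured ball around a point, and
let $L$ be the complex link there. Then $H^2(U,\Q)\to H^2(L,\Q)$ is injective.
\end{lem}

\begin{proof}
We use the notation of Section \ref{sec:cycles}. The space $U$ is homotopy
equivalent to the boundary $M$ of $X\cap B_\eps\cap z^{-1}(\Delta)$; see
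\cite[II.2]{GM}. By Lemma \ref{transverse}, $M$ is the union of a bundle over
$\partial\Delta$ with fiber $L=L_\delta$ and of a product $\partial L\times\Delta$.
So $M-L$ has the closed subset $\partial L\times(\Delta-\{\delta\})$, whose
compactly supported cohomology is zero. The complement of this subset is
$L^\circ\times(0,1)$, where $L^\circ=L-\partial L$. Therefore
$H^2(M,L;\Q)\cong H^1_c(L^\circ,\Q)$.

By Theorem \ref{perverse}, the sheaves $\pH^j(\Q_X)$ with $j\le2$ have finite
support. Thus $\Q_X$ lies in perverse degrees $\ge3$ on a small punctured ball. As
$L^\circ$ is a hyperplane section transverse to the strata, $\Q_{L^\circ}$ lies in
perverse degrees $\ge2$. Since $L^\circ$ is Stein, $H^1_c(L^\circ,\Q)=0$ by
\cite[10.3.8]{KS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
a) The variety $X$ is normal. Suppose that some Weil divisor fails to be
$\Q$-Cartier, along a closed set $W$ of dimension $s$. A suitable multiple of it
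gives a reflexive sheaf $\mathcal M$ of rank one which is invertible off $W$, and no
positive reflexive power of which is invertible at any point of $W$.

Choose a map $X\to\A^s$ which is dominant on an $s$-dimensional component of $W$,
and pass to a very general fiber. As in Lemma \ref{permanence}(c), this fiber is
obtained from a model of $X$ by localization and field extension. So it inherits
the hypotheses on $X$, and the properties of $\mathcal M$ persist by faithful
flatness. After shrinking, we may thus assume that $X$ is irreducible and that $W$
is a single point $x$.

If $\dim X\le2$, then either $X$ is regular \cite{CHW}, or it is a surface with
rational singularities and hence $\Q$-factorial \cite{Lipman}. So $\dim X\ge3$.
The depth at $x$ is then at least $3$, by Theorem \ref{main1}(a) in the first case,
and because rational singularities are Cohen--Macaulay in the second. Hence
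$H^1(U,\cO)=0$ for $U$ as in Lemma \ref{inject}, and the first Chern class
$\Pic(U)\to H^2(U,\Z)$ is injective.

Let $\pi:\tilde X\to X$ be the blowup of $\mathcal M$, regarded as a fractional
ideal. It is an isomorphism over $X-\{x\}$, and $\mathcal M|_{X-\{x\}}$ extends to a
line bundle on $\tilde X$. The Chern class of that bundle restricts to an element
of $\Fil^1H^2(E,\C)$. By Theorem \ref{main2}(c), $c_1(\mathcal M)$ vanishes in
$H^2(L,\C)$. By Lemma \ref{inject}, it is torsion in $H^2(U,\Z)$. So a positive
power of $\mathcal M$ is trivial on $U$, and the corresponding reflexive power is
free at $x$. This is a contradiction.

b) We may assume that $\dim V>0$. Blow up the vertex of the cone, so that $E=V$.
The complex link is homotopy equivalent to $V-H$, where $H$ is a general hyperplane
section, and the map in Theorem \ref{main2}(c) is restriction.

For $1\le k\le n$, the kernel of $H^k(V,\C)\to H^k(V-H,\C)$ therefore contains
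$\Fil^1$. It also contains the complex conjugate of $\Fil^1$, so it is all of
$H^k(V,\C)$. Thus the Gysin map $H^{k-2}(H)\to H^k(V)$ is onto. If also
$k\le\dim V$, then $H^{k-2}(V)\cong H^{k-2}(H)$ by the Lefschetz hyperplane theorem,
and so $H^k(V)=[H]\cdot H^{k-2}(V)$. The result follows by induction on $k$.
\end{proof}

\begin{cor}\label{small}
Let $X$ be an affine variety with rational singularities which has a small
resolution. Then $X$ is $K_2$-regular if and only if it is smooth.
\end{cor}

\begin{proof}
If $X$ is $K_2$-regular, it is $\Q$-factorial by Theorem \ref{main3}(a). The
exceptional locus of a resolution of a $\Q$-factorial variety has pure codimension
one, so a small resolution is an isomorphism. The converse is Quillen's homotopy
invariance.
\end{proof}

\begin{ex}
The threefold $xy=zw$ has rational singularities and a small resolution, and it is
$K_1$-regular by \cite[Theorem A]{Shen}. So $K_2$ cannot be replaced by $K_1$ in
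Theorem \ref{main3}(a) or in Corollary \ref{small}. The exceptional curve of the
small resolution also shows that Theorem \ref{main2}(c) fails for $k=n+1$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{BH} T. Bloom and M. Herrera, De Rham cohomology of an analytic space,
\emph{Invent. Math.} 7 (1969), 275--296.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry},
Springer, 1998.

\bibitem{BPS} A. Burke, M. Popa and W. Shen, Negative $K$-theory, motivic
cohomology, and Hodge theory, arXiv:2607.12672.

\bibitem{CHWW} G. Corti\~nas, C. Haesemeyer, M. E. Walker and C. Weibel, Bass'
$NK$ groups and $cdh$-fibrant Hochschild homology, \emph{Invent. Math.} 181 (2010),
421--448.

\bibitem{CHW} G. Corti\~nas, C. Haesemeyer and C. Weibel, $K$-regularity,
$cdh$-fibrant Hochschild homology, and a conjecture of Vorst, \emph{J. Amer. Math.
Soc.} 21 (2008), 547--561.

\bibitem{Del70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points
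singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Del74} P. Deligne, Th\'eorie de Hodge III, \emph{Publ. Math. IH\'ES} 44
(1974), 5--77.

\bibitem{DuBois} Ph. Du Bois, Complexe de de Rham filtr\'e d'une vari\'et\'e
singuli\`ere, \emph{Bull. Soc. Math. France} 109 (1981), 41--81.

\bibitem{GH} T. Geisser and L. Hesselholt, On a conjecture of Vorst,
arXiv:0911.2752.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory},
Springer, 1988.

\bibitem{Griffiths} P. Griffiths, On the periods of certain rational integrals I,
II, \emph{Ann. of Math.} 90 (1969), 460--541.

\bibitem{HHW} C. Haesemeyer and G. Henderson-Walshe, $K_2$-regularity is
equivalent to smoothness for toric varieties, arXiv:2608.27761.

\bibitem{HW} C. Haesemeyer and C. Weibel, $K_2$-regularity and normality,
arXiv:2501.01567.

\bibitem{HL} H. Hamm and L\^e D. T., Rectified homotopical depth and Grothendieck
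conjectures, in \emph{The Grothendieck Festschrift II}, Birkh\"auser, 1990,
311--351.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer,
1990.

\bibitem{KST} M. Kerz, F. Strunk and G. Tamme, Towards Vorst's conjecture in
positive characteristic, arXiv:1812.05342.

\bibitem{Le} L\^e D. T., The geometry of the monodromy theorem, in
\emph{C. P. Ramanujam, a Tribute}, Springer, 1978, 157--173.

\bibitem{Lipman} J. Lipman, Rational singularities, with applications to algebraic
surfaces and unique factorization, \emph{Publ. Math. IH\'ES} 36 (1969), 195--279.

\bibitem{MSS} L. Ma, K. Schwede and K. Shimomoto, Local cohomology of Du Bois
singularities and applications to deformations in families, \emph{Compos. Math.}
153 (2017), 2147--2170.

\bibitem{Malgrange} B. Malgrange, Int\'egrales asymptotiques et monodromie,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 405--430.

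\bibitem{Milnor} J. Milnor, \emph{Introduction to Algebraic $K$-Theory}, Princeton
Univ. Press, 1971.

\bibitem{SS} M. Satriano and W. Shen, $K$-regularity for finite quotient
singularities, arXiv:2609.21043.

\bibitem{Shen} W. Shen, On higher Du Bois singularities and $K$-regularity,
arXiv:2504.12402.

\bibitem{Varchenko} A. Varchenko, Asymptotic Hodge structure in the vanishing
cohomology, \emph{Math. USSR Izv.} 18 (1982), 469--512.

\bibitem{Vorst} T. Vorst, Localization of the $K$-theory of polynomial extensions,
\emph{Math. Ann.} 244 (1979), 33--53.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth
Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
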